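\documentclass[11pt, a4paper]{amsart}
\usepackage{amsmath, amssymb, amsthm, fullpage, enumerate}

\title{Components of Brill--Noether Loci on Covers of an Elliptic Curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{convention}[theorem]{Convention}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cW}{\mathcal W}
\newcommand{\cPbar}{\overline{\mathcal P}}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
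\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\pagestyle{plain}
\maketitle

\begin{abstract}
We describe the irreducible components of the Brill--Noether loci $W^r_d(X)$, for all $r$ and $d$, when $X$ is a general primitive cover of a general elliptic curve $E$, of any degree and genus. The components are classified by the direct images of their line bundles on $E$. The main point is an irreducibility theorem. Each Harder--Narasimhan stratum of the Picard variety of $X$ is irreducible as soon as its dimension is at least two, which is the counterpart for elliptic targets of a theorem of Larson, Larson and Vogt. The proof replaces the Picard variety by a product of pencils of elementary modifications. A maximum principle on the skeleton of a Tate curve shows that these special pencils behave like general ones, and a Bertini theorem applies to the general ones.
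\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The goal of this paper is to find the irreducible components of the varieties
\[
W^r_d(X)=\{L\in \Pic^d(X): h^0(L)\geq r+1\}
\]
for a curve $X$ that is general among the curves with a map of degree $k$ to an elliptic curve. For covers of $\PP^1$ the corresponding problem was solved in~\cite{Lar,LLV}. For covers of an elliptic curve, Knutsen and Lelli-Chiesa treated pencils~\cite{KLC}. We treat linear series of every rank, by showing that natural strata of $\Pic^d(X)$ are irreducible.

\subsection{Results}

We work over $\CC$ and fix integers $g,k\geq 2$. A cover $f:X\to E$ of an elliptic curve is \textit{primitive} if it is surjective on fundamental groups. Simply branched primitive covers of $E$ of degree $k$ and genus $g$ form an irreducible Hurwitz space~\cite{GK,Buj}. A \textit{general cover} is a general member of this space, where $E$ is itself general.

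For $L\in\Pic^d(X)$, the bundle $f_*L$ has rank $k$ and degree $d-g+1$. We call a bundle on $E$ \textit{generic} if it is a direct sum of pairwise non-isomorphic stable bundles of the same slope. By Serre duality, we may restrict our study of $W^r_d(X)$ to $r\geq 1$ and $d\leq g-1$.

\begin{definition}\label{def: shape}
Let $p,a,q$ be nonnegative integers with sum $k$, and put
\[
\alpha=r+1-a,\qquad \beta=g-d+r-a,\qquad c=\alpha q+\beta p+a(\alpha+\beta)+a^2.
\]
The triple $(p,a,q)$ is a \textit{shape} if one of the following holds.
\begin{enumerate}[(i)]
\item $p=\alpha=0$, and either $q\geq 1$ or $\beta=0$. This is the \textit{classical shape}.
\item $p,q,\alpha\geq 1$ and $\alpha\beta\geq \alpha q+\beta p$.
\end{enumerate}
We write $W_{p,a,q}$ for the set of $L$ such that $f_*L\cong P\oplus\cO_E^{\oplus a}\oplus N$, where $P$ is generic of rank $p$ and degree $\alpha$, and $N$ is generic of rank $q$ and degree $-\beta$ with no trivial summand.
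\end{definition}

\begin{theorem}\label{thm: components}
Let $f:X\to E$ be a general cover, and let $r\geq 1$ and $d\leq g-1$. The irreducible components of $W^r_d(X)$ are the closures of the irreducible components of the loci $W_{p,a,q}$, as $(p,a,q)$ ranges over the shapes. Put $\epsilon=1$ if $a=0$, and $\epsilon=0$ otherwise.
\begin{enumerate}[(i)]
\item The locus $W_{p,a,q}$ is nonempty if and only if $g-c\geq\epsilon$. It is then smooth of pure dimension $g-c$.
\item If $g-c>\epsilon$ and $q\geq1$, then $W_{p,a,q}$ is irreducible.
\end{enumerate}
\end{theorem}

When $g-c=\epsilon$, the locus is a finite set if $a>0$, and a finite union of translates of $f^*\Pic^0(E)$ if $a=0$. The only shape with $q=0$ is the classical one for $(r,d)=(k-1,g-1)$. We do not decide irreducibility in that case.

\begin{example}
Let $k=4$, $r=3$, $d=g-5$ and $g\geq 30$. The shapes are
\[
(1,0,3),\quad (2,0,2),\quad (1,1,2),\quad (3,0,1),\quad (2,1,1),\quad (1,2,1).
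\]
Thus $W^3_{g-5}(X)$ has exactly six irreducible components. Their codimensions are $20$, $24$, $24$, $28$, $28$ and $28$.
\end{example}

The largest component is given by a short formula. Write $\rho=g-(r+1)(g-d+r)$.

\begin{corollary}\label{cor: dimension}
In the situation of Theorem~\ref{thm: components}, the locus $W^r_d(X)$ is nonempty if and only if $\rho\geq 0$ or $d\geq k(r+1)$. In that case
\[
\dim W^r_d(X)=\max\{\rho,\ d-k(r+1)+1\}.
\]
\end{corollary}

These statements come from a theorem on a finer stratification. By Atiyah's classification, a bundle $V$ on $E$ is a direct sum of \textit{blocks} $V_1,\ldots,V_m$. Each $V_i$ is an iterated extension of one stable bundle, and these $m$ stable bundles are distinct. A block is \textit{simple} if it is stable. The \textit{type} $\tau$ of $V$ is its isomorphism class, up to twisting the blocks separately by line bundles of degree $0$ while keeping their stable bundles distinct. Put
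\[
u(\tau)=\dim\End(V)-m,\qquad \Sigma_\tau=\{L\in\Pic(X): f_*L\text{ has type }\tau\}.
\]

\begin{theorem}\label{thm: strata}
Let $f:X\to E$ be a general cover and $\tau$ a type of rank $k$.
\begin{enumerate}[(i)]
\item The locus $\Sigma_\tau$ is nonempty if and only if $u(\tau)\leq g-1$. It is then smooth of pure dimension $g-u(\tau)$.
\item If $u(\tau)\leq g-2$ and $\tau$ has a simple block of minimal slope, then $\Sigma_\tau$ is irreducible.
\end{enumerate}
In particular, if the locus of $L$ for which $f_*L$ has a given Harder--Narasimhan polygon has dimension at least $2$, then it is irreducible.
\end{theorem}

The proof has three steps.
\begin{enumerate}[(A)]
\item We specialize $X$ to an \'etale cover of $E$ with $g-1$ nodes. The direct images of sheaves on this curve are twists of elementary modifications of one bundle $V_0$ at $g-1$ points. At each point, the hyperplane that defines the modification moves in a special pencil.
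\item For general pencils, the strata are irreducible by a Bertini theorem. It follows that the normalized closures of the strata give connected loci for all pencils, including the special ones.
\item For the special pencils, these loci are also normal. This is a transversality statement, which we prove by following the norm of an endomorphism around the skeleton of a Tate curve.
\end{enumerate}

\subsection{Context and Motivation}

For a general curve, $W^r_d$ has dimension $\rho$~\cite{GH}, is smooth away from $W^{r+1}_d$~\cite{Gie}, and is irreducible when $\rho>0$~\cite{FL}. For a general cover of $\PP^1$ it may have several components of different dimensions. Its dimension was computed by Pflueger~\cite{Pf} and by Jensen and Ranganathan~\cite{JR}, using tropical methods. H.~Larson~\cite{Lar} and Cook-Powell and Jensen~\cite{CPJ} explained the components by means of the splitting type of $f_*L$. Larson proved that the splitting loci are smooth of the expected dimension. Their irreducibility is a separate and later theorem of E.~Larson, H.~Larson and Vogt~\cite{LLV}, proved through limit linear series and reduced words in the affine symmetric group.

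Much less is known for targets of positive genus, as is pointed out in~\cite{KLC}. That paper determines the Brill--Noether theory of pencils on a general primitive cover of any given elliptic curve. Kemeny proved Green's conjecture for general elliptic covers~\cite{Kem}, and Jensen bounded their Prym--Brill--Noether loci~\cite{Jen}. Coskun, Larson and Vogt showed that the direct image of a general bundle under a general cover is semistable~\cite{CLV}. One new difficulty is that bundles on $E$ have moduli. Another is that Picard varieties of degenerations in which $E$ acquires a node are not proper. Our results require $E$ to be general, which~\cite{KLC} does not, and we do not treat targets of genus at least $2$.

Several of our ingredients have precedents. The nodal cover in (A) is the one used in~\cite{CLV}. Larson~\cite{Lar} proves smoothness of splitting loci by studying limits of endomorphisms of $f_*L$ that preserve orders of vanishing at points of total ramification. The algebra $\cA$ of Section~\ref{sec: local} is a version of this notion. Comparing slopes along a skeleton to prove a Petri theorem is the method of Jensen and Payne~\cite{JP}. The use of derivatives in the moduli of the curve goes back to Arbarello and Cornalba~\cite{AC}. The Bertini theorem in (B) is due to Debarre~\cite{Deb}.

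\section{Vector bundles on an elliptic curve}\label{sec: bundles}

\subsection{Types and strata}

We use the following facts from~\cite{At}. An indecomposable bundle on $E$ is semistable. It has the form $S\otimes I_j$, where $S$ is stable and $I_j$ is the indecomposable iterated extension of $j$ copies of $\cO_E$. For semistable $V$ and $V'$ with slopes $\mu<\mu'$, we have
\[
\dim\Hom(V,V')=\rk V\rk V'\,(\mu'-\mu),\qquad \Hom(V',V)=0.
\]
Two indecomposable bundles of equal slope admit a nonzero map if and only if they have the same $S$. It follows that
\begin{equation}\label{eq: u}
u(\tau)=\sum_{\mu(V_i)>\mu(V_j)}(\deg V_i\rk V_j-\deg V_j\rk V_i)+\sum_i(\dim\End(V_i)-1).
\end{equation}
Keeping only the terms with $V_i$ of maximal slope gives
\begin{equation}\label{eq: slope}
u(\tau)\geq k\,(\mu_{\max}(V)-\mu(V)).
\end{equation}

Let $\Bun$ be the stack of bundles of rank $k$ and a fixed degree. It is smooth and irreducible. By Serre duality, the dual of the deformation space of $V$ is $\End(V)$.

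Each Harder--Narasimhan stratum of $\Bun$ is smooth and locally closed, and its codimension is the first sum in~\eqref{eq: u}. It maps smoothly to a product of stacks of semistable bundles~\cite{AB}. A Fourier--Mukai transform identifies the stack of semistable bundles of rank $k'$ and degree $d'$ with the stack of torsion sheaves of length $h=\gcd(k',d')$~\cite[Chapter~14]{Pol}. Locally this is $[\mathfrak{gl}_h/GL_h]$. Types correspond to Jordan types with unspecified eigenvalues, and these form smooth strata~\cite{Arn}.

Hence the bundles of type $\tau$ form a smooth, irreducible, locally closed substack $Z_\tau$ of codimension $u(\tau)$. It is invariant under twisting by $\Pic^0(E)$, so its conormal vectors are endomorphisms of trace zero. If $V$ is semistable, its conormal space consists of the endomorphisms with trace zero on every block. We write $\overline Z_\tau$ for the closure of $Z_\tau$, and $\widetilde Z_\tau$ for the normalization of $\overline Z_\tau$.

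\subsection{Transversal families}

\begin{definition}
Let $U$ be a smooth variety. A morphism $\Psi:U\to\Bun$ is \textit{transversal} at a point with image $V$ in the following two cases.
\begin{enumerate}[(i)]
\item $V$ is unstable, and $\Psi$ is smooth at the point.
\item $V$ is semistable, and $\Psi$ is transverse at the point to the stratum $Z_\tau$ containing $V$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem: transversal}
The locus where $\Psi$ is transversal is open. Suppose that $\Psi$ is transversal everywhere, and let $U_t$ be a general fiber of a dominant morphism from $U$ to a variety. Then for every $\tau$:
\begin{enumerate}[(i)]
\item $\Psi|_{U_t}$ is transverse to $Z_\tau$;
\item the preimage of $Z_\tau$ in $U_t$ is dense in the preimage of $\overline Z_\tau$;
\item $U_t\times_{\Bun}\widetilde Z_\tau$ is normal.
\end{enumerate}
\end{lemma}

\begin{proof}
Near a semistable bundle with $m$ blocks, $\Bun$ has a smooth chart that is open in
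\[
\prod_{i=1}^m\mathfrak{gl}_{h_i}=\CC^m\times\prod_{i=1}^m\mathfrak{sl}_{h_i}.
\]
In this chart every stratum is locally the product of $\CC^m$ with a subset of the second factor. Transversality at the given bundle says that the induced map to $\prod\mathfrak{sl}_{h_i}$ is smooth. This implies transversality at nearby points. Near an unstable bundle, $\Psi$ itself is smooth.

In both cases, the preimages of $Z_\tau$, $\overline Z_\tau$ and $\widetilde Z_\tau$ are locally obtained by smooth base change. So (i)--(iii) hold with $U$ in place of $U_t$. They pass to a general fiber in characteristic zero, and only finitely many types occur on $U$.
\end{proof}

\section{Pencils of modifications and nodal covers}\label{sec: pencils}

\subsection{Elementary modifications}

Let $V_0$ be a bundle of rank $k$, let $y_1,\ldots,y_n$ be distinct points of $E$, and let $\varphi_i$ be a nonzero linear form on the fiber $V_0|_{y_i}$. The associated \textit{modification} is the kernel $V$ of the map $V_0\to\bigoplus\CC_{y_i}$ given by the $\varphi_i$. Fix one of the points, drop the index, and choose a local coordinate $t$ and a local trivialization of $V_0$.

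\begin{lemma}\label{lem: pairing}
Every $\theta\in\End(V)$, viewed as a meromorphic endomorphism of $V_0$, has an expansion
\[
\theta=t^{-1}\,v\otimes\varphi+\theta^\circ+O(t),\qquad \varphi(v)=0,\qquad \varphi\circ\theta^\circ=\nu\,\varphi,
\]
for a vector $v$ and a scalar $\nu$. Up to nonzero constants, $\theta$ pairs with first order deformations of $V$ as follows.
\begin{enumerate}[(i)]
\item Replacing $\varphi$ by $\varphi+\varepsilon\varphi'$ gives $\varphi'(v)$.
\item Moving the point $y$, with $\varphi$ constant in the trivialization, gives $\nu$.
\item Twisting by $\Pic^0(E)$ gives $\tr\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Locally, $V$ is generated by $tV_0$ and the constant sections in $\ker\varphi$. Since $\theta(tV_0)\subset V$, the pole is at most simple and the residue has image in $\ker\varphi$. Applying $\theta$ to the constant sections shows that the residue kills $\ker\varphi$ and that $\theta^\circ$ preserves it.

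A deformation that is given near $y$ by $(1+\varepsilon\Xi)V$, with $\Xi$ meromorphic, pairs with $\theta$ to give the residue of $\tr(\Xi\theta)$. Choose $e$ with $\varphi(e)=1$. For (i) take $\Xi=-e\otimes\varphi'$, and for (ii) take $\Xi=-t^{-1}e\otimes\varphi$. Part (iii) holds because the trace is dual to the map $H^1(\cO_E)\to H^1(\mathcal{E}nd\,V)$.
\end{proof}

The kernel of $V|_{y_i}\to V_0|_{y_i}$ is a line $\kappa_i$. To give $V_0$ and the hyperplanes $\ker\varphi_i$ is the same as to give $V$ and the lines $\kappa_i$.

\subsection{The space of pencils}\label{sec: space}

Let $\PP_i\cong\PP^{k-1}$ be the space of hyperplanes in $V_0|_{y_i}$. A \textit{pencil datum} is a tuple
\[
\mathfrak t=(V_0;\,y_1,\ldots,y_n;\,\ell_1,\ldots,\ell_n),
\]
where $\ell_i\subset\PP_i$ is a line. Taking modifications defines a morphism
\[
\Psi_{\mathfrak t}:B_{\mathfrak t}=\ell_1\times\cdots\times\ell_n\longrightarrow\Bun.
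\]

Let $V_0$ range over a smooth irreducible variety that is a $GL_N$-torsor over an open substack of the stack of bundles, chosen to contain all the bundles that we use. Then pencil data are parametrized by a smooth irreducible variety $T$. The $B_{\mathfrak t}$ are the fibers of a projective morphism $\cB\to T$. The description in terms of the lines $\kappa_i$ shows that $\cB\to\Bun$ is smooth, and that the preimage of each $Z_\tau$ is irreducible or empty.

\subsection{Nodal covers}\label{sec: nodal}

Let $\pi:E'\to E$ be a cyclic \'etale cover of degree $k$, and let $\sigma$ generate its deck group. Choose a tuple $x=(x_1,\ldots,x_n)$ of points of $E'$ with distinct images $y_i$. Gluing $x_i$ to $\sigma x_i$ for every $i$ gives a nodal curve $X_0$ of genus $n+1$, with a map of degree $k$ to $E$.

Fix a line bundle $L'$ of degree $d$ on $E'$ and put $V_0=\pi_*L'$. Near $y_i$, we trivialize $V_0$ by trivializing $L'$ on each sheet. The \textit{special pencil} $\ell_i$ is spanned by the evaluations at $x_i$ and at $\sigma x_i$. We write $B_x$ for the product of the special pencils.

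A point of $B_x$ defines a torsion-free sheaf of rank one on $X_0$. It consists of the sections of $L'$ killed by the $\varphi_i$, and its direct image on $E$ is the corresponding modification. It is a line bundle exactly when no $\varphi_i$ is a multiple of one of the two evaluations. Twisting by $\Pic^0(E)$ gives a morphism to the compactified Picard variety,
\begin{equation}\label{eq: cover}
\Pic^0(E)\times B_x\longrightarrow\overline{\Pic}{}^{\,d}(X_0).
\end{equation}
Since $\pi^*:\Pic^0(E)\to\Pic^0(E')$ is an isogeny, this morphism is finite and surjective, and it is \'etale over the locus of line bundles.

Let $U$ be the total space of the varieties $\Pic^0(E)\times B_x$ as $x$ varies, and let $\Psi:U\to\Bun$ send a point to the twisted modification.

\begin{proposition}\label{prop: transversal}
If $E$ is general, then $\Psi$ is transversal at every point of $U$ that lies over a general $x$.
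\end{proposition}

\section{Tropicalizing endomorphisms}\label{sec: tropical}

In this section we prove Proposition~\ref{prop: transversal}. By Lemma~\ref{lem: pairing}, an endomorphism $\theta$ of a modification $V$ annihilates the image of $d\Psi$ if and only if it satisfies the following conditions.
\begin{enumerate}[(C1)]
\item $\tr\theta=0$.
\item For each $i$, the coordinates of $v_i$ on the sheets through $x_i$ and $\sigma x_i$ vanish.
\item For each $i$, we have $\varphi_i\circ\theta_i^\circ=0$.
\end{enumerate}
We must show that such a $\theta$ is zero if $V$ is unstable, and also if $V$ is semistable and $\theta$ has trace zero on every block.

\subsection{The local calculation}\label{sec: local}

Let $\zeta$ be a primitive $k$th root of unity, put $z=w^k$, and let $\sigma$ act on $\CC(w)$ by $(\sigma s)(w)=s(\zeta w)$. For $s\neq0$ put $e(s)=-\ord_0s-\ord_\infty s$. Every $\CC(z)$-linear endomorphism of $\CC(w)$ has the form $\psi=\sum_{j=0}^{k-1}\psi_j\sigma^j$ with $\psi_j\in\CC(w)$. We put
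\[
\ord_0\psi=\min_j\ord_0\psi_j=\min_{s\neq0}(\ord_0\psi s-\ord_0s).
\]
The two minima agree, as one sees by testing on monomials. We define $\ord_\infty\psi$ in the same way.

Let $M$ be one of the $\CC[z^{\pm1}]$-modules
\[
\CC[w^{\pm1}]\qquad\text{or}\qquad M_\varphi=\{s\in\CC[w^{\pm1}]:\lambda s(1)+\lambda's(\zeta)=0\},\quad(\lambda,\lambda')\neq(0,0).
\]
The second is a modification of the first at $z=1$, in the trivialization $s\mapsto(s(\zeta^lw))_l$. So (C2) and (C3) make sense for endomorphisms of $M_\varphi$. They are vacuous for $\CC[w^{\pm1}]$.

Put $c_j=\lambda+\lambda'\zeta^j$. At most one $c_j$ vanishes, with $j$ taken modulo $k$. If one does, we call $M_\varphi$ \textit{critical}. We choose $k$ elements of $M$ as follows.
\begin{itemize}
\item For $\CC[w^{\pm1}]$, take $s_j=w^j$ for $0\leq j<k$. These have $e=0$.
\item For non-critical $M_\varphi$, take $s_j=w^j(c_{j+1}-c_jw)$ for $0\leq j<k$. These have $e=1$.
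\item If $c_i=0$, take the same $s_j$ for $i<j<i+k-1$, together with
\[
s_+=w^i,\qquad s_-=w^{i+k-1}(w-1)(w-\zeta).
\]
Here $e(s_+)=0$ and $e(s_-)=2$.
\end{itemize}
In each case, the orders at $0$ of the chosen elements are distinct modulo $k$, and so are their orders at $\infty$. Hence the order at $0$ or $\infty$ of a $\CC(z)$-linear combination is the least of the orders of its terms. It follows that their determinant in the monomial basis has $\frac1k\sum e(s_j)$ zeros in $\CC^*$. This is the colength of $M$ in $\CC[w^{\pm1}]$, so they form a basis of $M$.

Consider the algebra
\[
\cA=\{\psi\in\End(M):\ord_0\psi\geq0,\ \ord_\infty\psi\geq0\}.
\]
It is spanned by the elementary maps $s_j\mapsto z^ms_l$ that it contains, where the other basis vectors are sent to zero. The two orders of such a map add up to $e(s_j)-e(s_l)$, and neither order is zero if $j\neq l$. Therefore $\cA$ is spanned by the constant diagonal matrices, together with
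\[
\iota:s_-\mapsto zs_+
\]
when $M$ is critical. Both orders of $\iota$ equal $1$. Taking the \textit{diagonal part} is an algebra homomorphism $\cA\to\CC^k$, whose kernel is $\CC\iota$ or zero.

\begin{lemma}\label{lem: local}
Let $\theta\in\cA$ be nonzero and satisfy \textup{(C1)--(C3)}. Let $(h_j)$ be its diagonal part.
\begin{enumerate}[(i)]
\item Some $h_j$ is nonzero. In particular $\ord_0\theta=\ord_\infty\theta=0$.
\item If $M$ is critical, then $h_+=h_-$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), we must exclude $\theta=\iota$. This map has a pole at $z=1$. Otherwise it would be an endomorphism of $\CC[w^{\pm1}]$ with both orders positive, and there is no such nonzero endomorphism. The image of $\iota$ is spanned by $w^i$, which is nonzero on every sheet. So no coordinate of its residue vector $v$ vanishes, contradicting (C2).

For (ii), suppose that $h_+\neq h_-$. Adding a multiple of $zs_+$ to $s_-$ makes $\theta$ diagonal and does not change the orders of $s_-$. Let $(A_{jl})$ be the matrix of $\nabla=z\,d/dz$ in the resulting basis, and put
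\[
\omega=\sum_jh_jA_{jj}\,\frac{dz}{z}.
\]
This form on the $z$-line is regular away from $0$, $1$ and $\infty$. Its residues at $0$ and $\infty$ are $\frac1k\sum h_j\ord_0s_j$ and $\frac1k\sum h_j\ord_\infty s_j$.

Near $z=1$, use the frame of $M$ formed by a basis of $\ker\varphi$ and by $(z-1)e$, where $\varphi(e)=1$. In this frame $\nabla$ has a simple pole, whose residue is the projection onto the last vector. The residue of $\omega$ is the trace of the product of $\theta$ with this projection. That trace is $\varphi(\theta^\circ e)$, which vanishes by (C3).

The residue theorem now gives $\sum h_je(s_j)=0$. By (C1) we also have $\sum h_j=0$. Subtracting, we find $h_--h_+=0$, a contradiction.
\end{proof}

\subsection{The maximum principle}

Let $K$ be a complete, algebraically closed, non-archimedean extension of $\CC$, with residue field $\CC$ and $|K^*|=\mathbb R_{>0}$. We use standard facts on Tate curves and meromorphic functions from~\cite{FvdP}. Take
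\[
E'=K^*/\varpi^{\mathbb Z},\qquad E=K^*/\varpi^{k\mathbb Z},\qquad \pi(w)=w^k,\qquad \sigma(w)=\zeta w,
\]
where $0<|\varpi|<1$. On skeleta, $\pi$ is a bijection between two circles with expansion factor $k$. Choose $x_1,\ldots,x_n$ over distinct points of the skeleton of $E'$. This means that the $|x_i|$ are distinct modulo $|\varpi|^{\mathbb Z}$.

The pullback of $L'$ to $K^*$ is trivial, with a monomial as factor of automorphy. Let $V$ be a modification given by a point of $B_x$. An endomorphism $\psi$ of $V$ pulls back to an operator $\sum\psi_j\sigma^j$, with $\psi_j$ meromorphic on $K^*$. For $R>0$, let $|\cdot|_R$ be the Gauss norm of radius $R$, and put
\[
\|\psi\|_R=\max_j|\psi_j|_R.
\]
This is the operator norm of $\psi$ for $|\cdot|_R$. Multiplication by a monomial only rescales a Gauss norm, so $\|\psi\|_{|\varpi|R}=\|\psi\|_R$. For $\psi\neq0$, the function $\log\|\psi\|_R$ is thus a continuous, piecewise linear function on the skeleton.

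Fix $R$ and rescale $w$ so that $R=1$. If the circle $|w|=1$ contains a lift of some $x_i$, we arrange that this lift is $w=1$, and we scale $\varphi_i=(\lambda,\lambda')$ so that $\max(|\lambda|,|\lambda'|)=1$. The sections of $V$ on this circle of norm at most $1$ reduce to one of the modules $M$ of Section~\ref{sec: local}. We write $\cA_R$ for the corresponding algebra.

If $\|\psi\|_R\leq1$, then $\psi$ reduces to an endomorphism $\overline\psi_R$ of $M$. The functions $(z-1)\psi_j$ are analytic on the circle and have norm at most $1$. So their Taylor coefficients at the $k$th roots of unity are integral, and (C1)--(C3) are preserved by reduction.

If $\|\psi\|_R=1$, then $\overline\psi_R\neq0$. The left and right derivatives of $\log\|\psi\|$ with respect to $\log R$ are then $\ord_0\overline\psi_R$ and $-\ord_\infty\overline\psi_R$. In particular,
\begin{equation}\label{eq: max}
\text{if $\|\psi\|$ has maximum $1$, attained at $R$, then }\ 0\neq\overline\psi_R\in\cA_R.
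\end{equation}

\begin{lemma}\label{lem: global}
Let $\theta\in\End(V)$ be nonzero and satisfy \textup{(C1)--(C3)}. Scale $\theta$ so that $\|\theta\|$ has maximum $1$. Then the eigenvalues of $\theta$ are integral, and there is a decomposition $V=\bigoplus_{h\in\CC}V^h$ with the following properties.
\begin{enumerate}[(i)]
\item $\theta$ preserves $V^h$, and its eigenvalues on $V^h$ reduce to $h$.
\item $V^h\neq0$ for some $h\neq0$.
\item $\Hom(V^h,V^{h'})=0$ whenever $h\neq h'$.
\end{enumerate}
\end{lemma}

\begin{proof}
By~\eqref{eq: max} and Lemma~\ref{lem: local}(i), the function $\|\theta\|$ is constant near each point where it attains its maximum. So it is identically $1$, and Lemma~\ref{lem: local} applies to $\overline\theta_R$ for every $R$.

The coefficients of the characteristic polynomial of $\theta$ are regular functions on $E$, hence constants. They are integral, and the polynomial reduces to $\prod_j(\xi-h_j)$, where $(h_j)$ is the diagonal part of $\overline\theta_R$. Group the eigenvalues of $\theta$ by their reductions $h$. The corresponding spectral projectors $\pi_h$ are polynomials in $\theta$ with integral coefficients. Let $V^h$ be the image of $\pi_h$. Then (i) holds, and (ii) follows from Lemma~\ref{lem: local}(i).

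Suppose that $\psi=\pi_{h'}\psi\pi_h$ is nonzero, with $h\neq h'$. Scale $\psi$ and choose $R$ as in~\eqref{eq: max}. The reduction of $\pi_h$ lies in $\cA_R$, and its diagonal part is the indicator function of $\{j:h_j=h\}$. The identity
\[
\overline\psi_R=\overline\pi_{h'}\,\overline\psi_R\,\overline\pi_h
\]
shows that the diagonal part of $\overline\psi_R$ is zero. Hence $M$ is critical and $\overline\psi_R$ is a nonzero multiple of $\iota$. The same identity then forces $h_+=h'$ and $h_-=h$. This contradicts Lemma~\ref{lem: local}(ii).
\end{proof}

\subsection{Proof of Proposition~\ref{prop: transversal}}

Transversality at all points over $x$ is a constructible condition on the irreducible variety of triples $(E',\sigma,x)$. The triples considered above are Zariski dense among its $K$-points. So it suffices to treat them.

Suppose that $\theta\neq0$ satisfies (C1)--(C3), and apply Lemma~\ref{lem: global}. Decompose each $V^h$ into indecomposable bundles. Two of these summands admit a nonzero map in some direction if they have different slopes, or if they belong to the same block. By (iii), they then lie in the same $V^h$.

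If $V$ is unstable, this gives $V=V^h$ for a single $h$. Then $kh=0$ by (C1), contradicting (ii). If $V$ is semistable, each block lies in some $V^h$, and the trace of $\theta$ on that block reduces to $h$ times its rank. By (ii), some block has nonzero trace. So $\theta$ is not conormal to the stratum of $V$. \qed

\section{Irreducibility of the strata}\label{sec: irreducible}

\begin{convention}
In this section we fix a type $\tau$, and write $u$, $Z$, $\overline Z$ and $\widetilde Z$ without reference to it. We put $n=g-1$, and use the space $T$ of Section~\ref{sec: space}.
\end{convention}

\subsection{General pencils: existence}

\begin{lemma}\label{lem: existence}
If $u\leq n$, then $\Psi_{\mathfrak t}^{-1}(Z)$ is nonempty for general $\mathfrak t\in T$. Consequently $\Psi_{\mathfrak t}^{-1}(\overline Z)$ is nonempty for every $\mathfrak t\in T$.
\end{lemma}

\begin{proof}
Take $V\in Z$. Its conormal space has dimension $u$ and contains no nonzero scalar. If $\theta$ is not a scalar, then for general $y$ there are a line $\kappa\subset V|_y$ and a linear form $\chi$ on $V|_y/\kappa$ such that $\chi(\theta\kappa)\neq0$. So we can choose, one at a time, $n$ triples $(y_i,\kappa_i,\chi_i)$ with distinct $y_i$ and nonzero $\chi_i$, such that no nonzero conormal vector satisfies $\chi_i(\theta\kappa_i)=0$ for all $i$.

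The lines $\kappa_i$ exhibit $V$ as a modification of a bundle $V_0$, with $V|_{y_i}/\kappa_i=\ker\varphi_i$. Extend $\chi_i$ to a form $\varphi_i'$ on $V_0|_{y_i}$, and let $\ell_i$ be spanned by $\varphi_i$ and $\varphi_i'$. The vector $v_i$ of Lemma~\ref{lem: pairing} is the image under $\theta$ of a generator of $\kappa_i$, taken modulo $\kappa_i$. By part (i) of that lemma, $\Psi_{\mathfrak t}$ is transverse to $Z$ at $V$ for this datum $\mathfrak t$.

The preimage of $Z$ in $\cB$ is therefore smooth over $T$ at this point, and dominates $T$. The last assertion follows because $\cB\to T$ is proper.
\end{proof}

\subsection{General pencils: connectedness}

We recall Debarre's Bertini theorem~\cite{Deb}, with its short proof. For a set $I$ of indices, $p_I$ denotes the projection to the factors indexed by $I$.

\begin{lemma}\label{lem: bertini}
Let $Y$ be an irreducible variety with a morphism to $\PP_1\times\cdots\times\PP_n$, and let $b_1,\ldots,b_n\geq0$. Suppose that $\dim p_I(Y)>\sum_{i\in I}b_i$ for every nonempty $I$. Then the preimage in $Y$ of a product of general linear subspaces of codimensions $b_i$ is irreducible.
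\end{lemma}

\begin{proof}
We use induction on $\sum b_i$. Suppose that $b_i\geq1$. Then $\dim p_i(Y)\geq2$, so the preimage $Y'$ of a general hyperplane of $\PP_i$ is irreducible by Bertini's theorem. We check the hypothesis for $Y'$, with $b_i$ lowered by one.

If $i\in I$, then $\dim p_I(Y')=\dim p_I(Y)-1$. Suppose that $i\notin I$. If $\dim p_{I\cup\{i\}}(Y)>\dim p_I(Y)$, then $\dim p_I(Y')=\dim p_I(Y)$. Otherwise
\[
\dim p_I(Y')=\dim p_{I\cup\{i\}}(Y)-1>\sum_{j\in I}b_j.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop: connected}
Suppose that $u\leq n-1$ and that $\tau$ has a simple block of minimal slope. Then $B_{\mathfrak t}\times_{\Bun}\widetilde Z$ is connected for every $\mathfrak t\in T$.
\end{proposition}

\begin{proof}
For $V\in Z$, write $V=F\oplus N$, where $N\neq0$ is the sum of the simple blocks of minimal slope and $F$ is the sum of the other blocks. Since $\Hom(F,N)=0$, the subbundle $F$ is canonical.

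\smallskip
\textit{Step 1: all hyperplanes.} Fix a general $(V_0;y_1,\ldots,y_n)$, so that $V_0$ is semistable. Let $Y\subset\prod\PP_i$ be the locus of modifications of type $\tau$. It is nonempty by Lemma~\ref{lem: existence}. We claim that it is irreducible.

Let $Y^\circ\subset Y$ be the locus where $\kappa_i\not\subset F|_{y_i}$ for all $i$. Equivalently, $F\to V_0$ is injective on the fibers at the $y_i$. As $V_0$ and the $y_i$ vary, the varieties $Y$ sweep out an irreducible family, parametrized by $V\in Z$, the points $y_i$ and the lines $\kappa_i$. Since $\rk F<k$, the conditions on the $\kappa_i$ hold on a dense open part of this family. So $Y^\circ$ is dense in $Y$ for our general choice.

By~\eqref{eq: slope} and $u<n$, we have
\[
\mu_{\max}(V)<\mu(V)+\frac nk=\mu(V_0).
\]
Hence $\Ext^1(F,V_0)=0$. The spaces $\Hom(F,V_0)$ therefore form a vector bundle over an irreducible variety parametrizing the bundles of the type of $F$. Restrict to the open set of maps that are injective on the fibers at the $y_i$. Over it, the choices of hyperplanes containing the subspaces $F|_{y_i}$ form a bundle of products of projective spaces. Call its total space $Q$. It is irreducible.

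A point of $Q$ gives a modification $V$ that contains $F$. Consider the open condition that $V/F$ is a generic bundle sharing no stable factor with $F$. When it holds, we have $\Ext^1(V/F,F)=\Hom(F,V/F)^\vee=0$, so $V$ has type $\tau$. The open subset of $Q$ that it defines maps onto $Y^\circ$. This proves the claim.

\smallskip
\textit{Step 2: general pencils.} For general $\mathfrak t$, the locus $\Psi_{\mathfrak t}^{-1}(Z)=Y\cap\prod\ell_i$ is nonempty, and its dimension is at least $n-u\geq1$. So its projection to some $\ell_i$ has positive dimension. The variety $T$ is irreducible and symmetric in the indices, so this holds for every $i$.

It follows that $p_I(Y)\cap\prod_{i\in I}\ell_i$ has positive dimension for every nonempty $I$. The lines are general, so
\[
\dim p_I(Y)>|I|\,(k-2).
\]
By Lemma~\ref{lem: bertini}, $\Psi_{\mathfrak t}^{-1}(Z)$ is irreducible for general $\mathfrak t$.

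\smallskip
\textit{Step 3: all pencils.} The morphism $\cB\to\Bun$ is smooth. So the preimage of $Z$ is open and dense in $\cB\times_{\Bun}\widetilde Z$, which is therefore irreducible. This variety is proper over $T$, and its general fiber is irreducible by Step~2. Since $T$ is normal, Zariski's connectedness theorem shows that all fibers are connected.
\end{proof}

\subsection{Smoothing the nodes}\label{sec: smoothing}

Let $X_0\to E$ be as in Section~\ref{sec: nodal}, with $x$ general. Over a disc around $y_i$, the curve $X_0$ consists of $k-2$ discs and a node $\xi^2=t^2$. Replacing each node by $\xi^2=(t-\gamma_i)^2-\delta_i$ gives a versal deformation of the cover. We take an algebraic model of it over a smooth pointed base $(\Delta,0)$ of dimension $2g-2$. The general member is smooth and simply branched. It is primitive by~\cite[Proposition~3.1]{CLV}. So a general member of this family is a general cover.

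Let $\cPbar\to\Delta$ be the relative compactified Picard scheme of degree $d$. It is proper~\cite{AK}. Its total space is smooth, because the family smooths the nodes independently~\cite{FGS}. After an \'etale base change it carries a universal sheaf, and direct image gives a morphism
\[
\Phi:\cPbar\longrightarrow\Bun.
\]
Locally near $x$, the morphism $\Psi$ of Proposition~\ref{prop: transversal} factors through $\Phi$ by~\eqref{eq: cover}. Since~\eqref{eq: cover} is surjective, $\Phi$ is transversal along the whole fiber over $0$. Transversality is open and $\cPbar$ is proper over $\Delta$. After shrinking $\Delta$, we obtain
\begin{equation}\label{eq: phi}
\Phi\text{ is transversal everywhere on }\cPbar.
\end{equation}
Twisting by line bundles from $E$ shows that only $d$ modulo $k$ matters. So a general cover satisfies the conclusions below in all degrees at once.

\subsection{Proof of Theorem~\ref{thm: strata}}

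By~\eqref{eq: phi} and Lemma~\ref{lem: transversal}, the locus $\Sigma_\tau$ of a general cover is either empty or smooth of pure dimension $g-u$. It is dense in the preimage of $\overline Z$. It is invariant under translation by $f^*\Pic^0(E)$, so it is empty if $u\geq g$.

Now suppose that $u\leq g-1$. Let $\Gamma=\Phi^{-1}(\overline Z)$, and let $\Gamma_0$ be its fiber over $0$. Then $\Gamma_0$ is the image under~\eqref{eq: cover} of $\Pic^0(E)\times C$, where $C\subset B_x$ is the preimage of $\overline Z$. By Lemma~\ref{lem: existence}, $C$ is nonempty. By Proposition~\ref{prop: transversal} and Lemma~\ref{lem: transversal}, it has pure dimension $n-u$. Hence $\dim\Gamma_0=g-u$. Every component of $\Gamma$ has dimension $\dim\Delta+g-u$, so $\Gamma$ dominates $\Delta$. This proves (i).

For (ii), we may assume that $1\leq u\leq n-1$, since $\Sigma_\tau$ is open when $u=0$. The variety $B_x\times_{\Bun}\widetilde Z$ is connected by Proposition~\ref{prop: connected}. Its product with $\Pic^0(E)$ is normal, by Proposition~\ref{prop: transversal} and Lemma~\ref{lem: transversal}(iii). So it is irreducible, and hence so are $C$ and $\Gamma_0$.

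We check that a general point of $\Gamma_0$ is a line bundle. Consider the divisor in $B_x$ on which $\varphi_i$ is evaluation at $x_i$. It is the product of the $n-1$ remaining special pencils for the bundle $L'(-x_i)$. Up to a twist by $\Pic^0(E)$, this bundle is independent of $x_i$. So Proposition~\ref{prop: transversal} applies with $n-1$ points, and $C$ meets the divisor in dimension at most $n-1-u$. The same holds with $\sigma x_i$ in place of $x_i$.

A general point of $\Gamma_0$ is thus a line bundle whose direct image lies in $Z$. At such a point, $\cPbar\to\Delta$ is smooth and~\eqref{eq: cover} is \'etale. By Lemma~\ref{lem: transversal}(i), the restriction of $\Phi$ to $\Pic^d(X_0)$ is transverse to $Z$ there. So $\Gamma\to\Delta$ is smooth at that point.

Suppose that the general fiber of $\Gamma$ has two irreducible components. Restrict to a general smooth curve through $0$, and make a finite base change so that the two components are defined over the base. Their closures are proper over the curve, and their special fibers have dimension $g-u$. Both special fibers are then equal to $\Gamma_0$. This is impossible at a point where $\Gamma\to\Delta$ is smooth, and (ii) follows.

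Finally, a Harder--Narasimhan stratum is a union of types. Among them, the type with only simple blocks has strictly smallest $u$, and this $u$ is the codimension of the stratum. Every component of the preimage of the stratum has at most that codimension. By (i), the corresponding $\Sigma_\tau$ is dense in the preimage, and (ii) applies to it. \qed

\section{The components of the Brill--Noether loci}\label{sec: components}

Throughout this section $r\geq1$ and $d\leq g-1$. Put $H_0=r+1$ and $H_1=g-d+r$, so that $H_1\geq H_0$. In the notation of Definition~\ref{def: shape},
\begin{equation}\label{eq: excess}
c=H_0H_1-(\alpha\beta-\alpha q-\beta p).
\end{equation}

\subsection{Brill--Noether loci on the elliptic curve}

Let $\cW\subset\Bun$ be the locus of bundles of degree $d-g+1$ with $h^0\geq H_0$. It is determinantal, so its components have codimension at most $H_0H_1$. At a bundle with $h^0=H_0$, its conormal space is the image of the map
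\begin{equation}\label{eq: petri}
H^0(V)\otimes H^0(V^\vee)\longrightarrow\End(V).
\end{equation}

Let $\cW_{p,a,q}$ be the locus of bundles $P\oplus\cO_E^{\oplus a}\oplus N$ as in Definition~\ref{def: shape}. Its twists by $\Pic^0(E)$ fill up a stratum $Z_\tau$. By~\eqref{eq: u}, we have $u(\tau)=c$ if $a=0$, and $u(\tau)=c-1$ if $a>0$. In both cases $\cW_{p,a,q}$ is irreducible of codimension $c$.

\begin{lemma}\label{lem: elliptic}
The irreducible components of $\cW$ are the closures of the loci $\cW_{p,a,q}$, as $(p,a,q)$ ranges over the shapes.
\end{lemma}

\begin{proof}
Let $V$ be a general point of a component. Suppose that $h^0(V)>H_0$. Pass to a subsheaf of colength one, and then to a bundle that contains this subsheaf with colength one. The resulting bundles form an irreducible family that lies in $\cW$ and contains $V$. Its general member has $h^0=h^0(V)-1$, which contradicts the choice of $V$. So $h^0(V)=H_0$.

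Split $V$ into its parts of positive, zero and negative slope. Small deformations of the first and last parts do not change $h^0$, so those parts are generic. Square matrices of a given corank form an irreducible variety. So the part of slope zero is the sum of $\cO_E^{\oplus a}$ and distinct nontrivial line bundles.

If the negative part is nonzero, then its sum with these line bundles deforms to a generic bundle without changing $h^0$. So the line bundles are absent. If the negative part is zero, then so is the positive part, since $\deg V\leq0$. In both cases $V\cong P\oplus\cO_E^{\oplus a}\oplus N$ as in Definition~\ref{def: shape}.

If $p=0$, this is the classical shape. If $p\geq1$, then $\beta\geq\alpha\geq1$, and hence $q\geq1$. The bound $c\leq H_0H_1$ and~\eqref{eq: excess} then give $\alpha\beta\geq\alpha q+\beta p$. So $(p,a,q)$ is a shape.

Conversely, let $V$ be a general point of $\cW_{p,a,q}$, for some shape. It suffices to show that~\eqref{eq: petri} has rank $c$. Its image is the direct sum of $\Hom(\cO_E^{\oplus a},P)$, $\End(\cO_E^{\oplus a})$, $\Hom(N,\cO_E^{\oplus a})$ and the image of the multiplication map
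\[
H^0(P)\otimes H^0(N^\vee)\longrightarrow\Hom(N,P).
\]
The first three have total dimension $a(\alpha+\beta)+a^2$. The space $\Hom(N,P)$ has dimension $\alpha q+\beta p$. So we need the multiplication map to be surjective, and we may assume that $p\geq1$.

The inequality defining a shape gives $\alpha>p$, so $P$ is globally generated. Let $G$ be the kernel of $H^0(P)\otimes\cO_E\to P$. Up to a shift, $G$ is the image of $P$ under the spherical twist along $\cO_E$, which is an autoequivalence~\cite{ST}. So each stable summand of $P$ contributes an indecomposable summand of $G$, and $G$ is semistable of slope $-\alpha/(\alpha-p)$.

The cokernel of the multiplication map embeds in $H^1(G\otimes N^\vee)=\Hom(G,N)^\vee$. The inequality $\alpha\beta\geq\alpha q+\beta p$ says that $\mu(G)\geq\mu(N)$. So $\Hom(G,N)=0$ if the inequality is strict. In the case of equality, it vanishes for general $N$.
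\end{proof}

\subsection{Proof of Theorem~\ref{thm: components}}

Let $\tau$ be the type attached to a shape. If $a=0$, then $W_{p,a,q}=\Sigma_\tau$. If $a>0$, then the block $\cO_E^{\oplus a}$ is either the only block of slope zero or the only block that is not simple. So twisting gives an isomorphism
\[
\Pic^0(E)\times W_{p,a,q}\cong\Sigma_\tau.
\]
If $q\geq1$, the summands of $N$ are simple blocks of minimal slope. Statements (i) and (ii) now follow from Theorem~\ref{thm: strata}.

It remains to identify the components of $W^r_d(X)$. By~\eqref{eq: phi}, the morphism $\Phi$ is smooth at every point with unstable direct image. A component of $W^r_d(X)$, for general $X$, is a component of a general fiber of a component of $\Phi^{-1}(\cW)$. So if its general point has unstable direct image, that point lies in $W_{p,a,q}$ for some shape, by Lemma~\ref{lem: elliptic}.

Suppose instead that the general point has semistable direct image, of type $\tau$. Then $d=g-1$, and the direct image has a block with stable factor $\cO_E$ and at least $H_0$ indecomposable summands. Each orbit of $\Pic^0(E)$ contains finitely many such points. So the component has codimension at least $u(\tau)+1$. By~\eqref{eq: u} we have $u(\tau)+1\geq H_0^2$, with equality only for the classical shape. Every component of $W^r_{g-1}(X)$ has codimension at most $H_0^2$, so equality holds.

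Conversely, let $(p,a,q)$ be a shape. For the classical shape, the rank computation in Lemma~\ref{lem: elliptic} is valid at every point of $\cW_{p,a,q}$, so this locus is open in $\cW$. For any other shape, $\cW_{p,a,q}$ consists of unstable bundles, and a dense open part of it is open in $\cW$. By smoothness of $\Phi$, every component of $W_{p,a,q}$ meets the preimage of that open part. In both cases, the closure of each component of $W_{p,a,q}$ is a component of $W^r_d(X)$. \qed

\subsection{Proof of Corollary~\ref{cor: dimension}}

Put $c_1=H_1+H_0(k-1)$, so that $g-c_1=d-k(r+1)+1$. If $\rho\geq0$, then $\dim W^r_d(X)\geq\rho$ by the classical existence theorem~\cite[Chapter~V]{ACGH}. If $d\geq k(r+1)$, then $W^r_d(X)$ contains the bundles $f^*A\otimes\cO_X(D)$, with $\deg A=r+1$ and $D$ effective of degree $d-k(r+1)$. These form a family of dimension $g-c_1$.

For the converse, consider a shape with $W_{p,a,q}$ nonempty. The classical shape has $g-c=\rho$. For any other shape, $\beta\geq\alpha$ shows that $c$ does not increase when $(p,q)$ is replaced by $(1,p+q-1)$. Therefore
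\[
c\geq c_1+a(H_1-k).
\]
If $H_1\leq k$, then $a\leq H_0$ gives $c\geq H_1+H_0(H_1-1)\geq H_0H_1$. Hence $\rho\geq g-c\geq0$. If $H_1>k$, then $g-c_1\geq g-c+a\geq\epsilon+a\geq1$. Hence $d\geq k(r+1)$ and $g-c\leq g-c_1$. \qed

\section{Applications to previous work}

\subsection{Pencils}

For $r=1$, Corollary~\ref{cor: dimension} shows that a general cover has gonality
\[
\min\left\{2k,\ \left\lfloor\frac{g+3}{2}\right\rfloor\right\},
\]
in agreement with~\cite{KLC}. There are at most two shapes. The shape $(1,0,k-1)$ occurs when $d\leq g-2k+3$. It gives the pencils pulled back from $E$, with base points added. The classical shape $(0,2,k-2)$ gives the base point free pencils that do not factor through $f$. For $k\geq3$ and $\rho\geq1$, Theorem~\ref{thm: components} shows that these pencils form a single irreducible component of $W^1_d(X)$.

\subsection{Semistability of direct images}

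By~\cite{CLV}, the direct image of a general line bundle under a general cover is semistable. Over an elliptic curve, we can say exactly how large the exceptional locus is.

\begin{corollary}
Let $f:X\to E$ be a general cover, and put $h=\gcd(k,d-g+1)$. If $h\geq g$, then $f_*L$ is semistable for every $L\in\Pic^d(X)$. If $h\leq g-1$, the locus where $f_*L$ is unstable has codimension $h$.
\end{corollary}

\begin{proof}
Let an unstable bundle of type $\tau$ have maximal destabilizing subbundle of rank $k'$ and degree $d'$. By~\eqref{eq: u},
\[
u(\tau)\geq kd'-k'(d-g+1),
\]
and the right side is a positive multiple of $h$. It equals $h$ for some $d'$ and some $0<k'<k$. For these values, the sum of two generic bundles of ranks $k'$ and $k-k'$ has $u(\tau)=h$. Now apply Theorem~\ref{thm: strata}(i).
\end{proof}

\end{document}
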